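\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=28mm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sL}{\mathcal L}
\newcommand{\sM}{\mathcal M}
\newcommand{\kb}{\overline k}
\newcommand{\Ga}{G_{\rm arith}}
\newcommand{\Gb}{\overline G}
\newcommand{\Gab}{\overline G_{\rm arith}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Swan}{Swan}
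\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\EP}{EP}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\GU}{\mathrm{GU}}

\begin{document}
\title{Bent functions of small degree and unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the bent functions $\Tr(f(x))$ on $\F_{2^n}$ for which the polynomial $f$ has degree at most $2^{n/6}$. Each of them is either quadratic or equivalent to a Kasami function. This classifies the polynomials that give bent functions over infinitely many binary fields, and it confirms the conjectured list of bent monomials for all exponents up to $2^{n/6}$. The proof shows that, in the non-quadratic case, the Walsh transform is governed by a local system with monodromy group $\PSU_3(q)$.
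\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Let $n$ be even, $N:=2^n$, $k:=\F_N$, and let $\Tr$ be the trace from $k$ to $\F_2$. Every Boolean function on $k$ has the form $\Tr f$ for a polynomial $f\in k[x]$. It is \emph{bent} if its Walsh transform
$$\widehat f(t):=\sum_{x\in k}(-1)^{\Tr(f(x)+tx)}$$
has absolute value $2^{n/2}$ for all $t\in k$. Equivalently, $\Tr(f(x+a)-f(x))$ is balanced for every $a\in k^\times$.

Five families of exponents $d$ are known for which some $\Tr(\alpha x^d)$ is bent. Those of Dillon, of Leander \cite{Le}, and of Canteaut, Charpin and Kyureghyan \cite{CCK} are
$$j(2^{n/2}-1),\qquad (2^{n/4}+1)^2,\qquad 2^{n/3}+2^{n/6}+1,$$
and they grow with the field. The Gold exponents $2^s+1$ and the Kasami exponents $4^s-2^s+1$ work over infinitely many fields. For the latter this is a theorem of Dillon and Dobbertin \cite{DD}, completed by Langevin and Leander \cite{LL}: if $\gcd(s,n)=1$, then $\Tr(\alpha x^{4^s-2^s+1})$ is bent exactly when $\alpha$ is not a cube in $k$. Computer searches for small $n$ have produced no other exponents, and it is conjectured that there are none, cf.\ \cite{Le,LL}.

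Call a polynomial \emph{exceptional bent} if it defines a bent function over infinitely many extensions of its field of coefficients. The analogous notion has been studied at length for APN functions \cite{AMR,HM}, planar functions \cite{Zi} and hyperovals \cite{CS}. In those problems the defining property says that an explicit variety has only trivial rational points. Bentness of a single Boolean function says instead that certain character sums vanish. As far as we know, the exceptional bent polynomials have not been classified, even among monomials.

In Theorem \ref{main} we solve this problem, with a uniform bound on the degree. We show that if $\deg f\le 2^{n/6}$ and $\Tr f$ is bent, then either $\Tr f$ is quadratic or, up to an affine function,
$$\Tr f(x)=\Tr\bigl(\alpha\,(L(x)+c)^{4^s-2^s+1}\bigr),$$
with $L$ an additive permutation of $k$, $\gcd(s,n)=1$, and $\alpha$ a non-cube. The third family displayed above shows that $1/6$ cannot be replaced by a constant larger than $1/3$. The conjecture on monomials follows for $d\le 2^{n/6}$ (Corollary \ref{mono}); for larger exponents it remains open. We also show that the other polynomials of small degree are far from bent (Corollary \ref{gap}).

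The Walsh transform is the trace function of an Airy sheaf in the sense of \v Such \cite{Su}. A fourth moment calculation shows that bentness over one large field forces all traces on a coset of the geometric monodromy group to be $\pm1$. To find the group we use \v Such's observation that the slopes of an Airy sheaf leave no room for small representations of its monodromy group. We combine it with a device of Alp\"oge, Katz, Navarro, O'Brien and Tiep \cite[Theorems 2.4 and 2.5]{AKNOT}, who play slopes against modular representations of almost simple groups. For monomials the monodromy groups are known from the work of Katz and Tiep \cite{KT}, which rests on a descent to hypergeometric sheaves. A general polynomial has no such descent, and we do not use their results. Our argument depends on the classification of finite simple groups. It leads to the groups $\PSU_\nu(q)$ in \S\ref{group}, and the traces on the distinguished coset force $\nu=3$ in \S\ref{cosets}. In \S\ref{local} we recover the polynomial from the ramification at infinity.

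\section{Background results on Airy sheaves and slopes}
For $f,g\in\kb[x]$ write $f\equiv g$ if $f-g=h^2-h$ for some $h\in\kb[x]$. Each class contains a unique \emph{reduced} polynomial, that is, one in which all exponents are odd. If $f,g\in k[x]$ and $f\equiv g$, then $\Tr f-\Tr g$ is constant.

Fix an odd prime $\ell$ and identify $\overline{\Q}_\ell$ with $\C$. Let $\sL_f$ be the Artin--Schreier sheaf of $f$. We call the sheaves $\sL_{at}$, $a\in\kb$, on the $t$-line \emph{additive characters}. Let $I\supset P$ be the inertia and wild inertia groups at $\infty$, with upper numbering filtration $I^u$. For $\sM$ lisse on $\A^1/\kb$, the compactly supported Euler characteristic is
$$\EP(\sM)=h^2_c(\sM)-h^1_c(\sM)=\rank\sM-\Swan_\infty\sM.$$

Let $f$ be reduced of degree $d\ge3$, and put $D:=d-1$, an even integer. The \emph{Airy sheaf} $\sF_f$ is the Fourier transform of $\sL_f$. It is lisse of rank $D$ on $\A^1$ and all its $\infty$-slopes are $1+1/D$, see \cite[Chapter 7]{Ka2} and \cite{Su}. Write $D=2^em$ with $m$ odd. By \cite[1.14]{Ka1}, $\sF_f$ is irreducible under $I$. Under $P$ it is a sum of $m$ distinct irreducibles of dimension $2^e$, which $I/P$ permutes transitively.

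For $\overline\Q_\ell$-coefficients the next lemma is due to \v Such \cite[proof of Proposition 11.1]{Su}; see also \cite[Lemma 5.1]{AKNOT}.

\begin{lem}\label{small}
Let $\sM$ be lisse on $\A^1/\kb$, with coefficients in $\overline\Q_\ell$ or in the algebraic closure of a finite field of odd characteristic. If $\rank\sM<D$ and all slopes of $\sM$ are at most $1+1/D$, then every composition factor of $\sM$ is an additive character.
\end{lem}

\begin{proof}
We may assume that $\sM$ is irreducible. By Hasse--Arf each slope has denominator less than $D$, so it is at most $1$. Every character of $I^1/I^{1+}$ is the restriction of an additive character \cite[8.5.7]{Ka1}. Hence, for a suitable $a$, the sheaf $\sM\otimes\sL_{at}$ has all slopes $\le1$ and at least one slope $<1$. Its Euler characteristic is then positive. So its $H^2_c$ is nonzero, and it is trivial.
\end{proof}

The slope hypothesis holds for every representation of the geometric monodromy group of $\sF_f$.

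\begin{lem}\label{euler}
\begin{enumerate}[\rm(i)]
\item For $a\in\kb$ we have $\EP(\End(\sF_f)\otimes\sL_{at})=\EP(\sL_{f(x+a)-f(x)})$.
\item We have $\Swan_\infty\End(\sF_f)=D^2-1$. Every direct summand of the traceless part $\End^0(\sF_f)$ has $H^2_c=0$ and $\EP=0$.
\item If $\sF_f$ and $\sF_g$ are isomorphic as representations of $P$, then $f\equiv g$.
\end{enumerate}
\end{lem}

\begin{proof}
Both sides of (i) compute the Euler characteristic of $\sL_{f(x)+f(y)+t(x+y+a)}$ on $\A^3$: project either to $t$ or to $(x,y)$. Taking $a=0$ gives $\EP(\End\sF_f)=1$. By irreducibility each summand of $\End^0(\sF_f)$ has $H^2_c=0$, hence $\EP\le0$. These numbers add up to $0$, which proves (ii). In (iii), $\sF_f\otimes\sF_g^\vee$ has the same rank and Swan conductor as $\End(\sF_f)$, so its $H^2_c$ is nonzero. Thus $\sF_f\cong\sF_g$, and we apply Fourier inversion.
\end{proof}

\section{A moment calculation}
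Now let $f\in k[x]$. Let $\sF$ be the constant twist of $\sF_f$ whose trace at $t\in k$ is $-\widehat f(t)/2^{n/2}$. Its stalks are the first cohomology groups of the curves $y^2+y=f(x)+tx$, normalized to have weight $0$. So $\sF$ has rational traces over all extensions of $k$, and its geometric and arithmetic monodromy groups satisfy
$$G\lhd\Ga\le\Sp(V),\qquad \dim V=D.$$
The group $G$ is irreducible and $G^\circ$ is semisimple \cite[1.3.9]{De1}. Hence $G$ has finite index in its normalizer in $\Sp(V)$. Let $X$ be the coset of $G$ that contains the Frobenius elements of degree one over $k$; it generates the finite cyclic group $\Ga/G$. Let $\chi$ be the character of $\Ga$ on $V$.

\begin{prop}\label{moment}
There is an integer $\kappa\ge0$ such that
$$\Bigl|\,\kappa-\frac1N\sum_{t\in k}\Bigl(\frac{\widehat f(t)^2}{N}-1\Bigr)^2\Bigr|<\frac{d^3}{\sqrt N}.$$
Moreover $\kappa=0$ if and only if $\chi^2=1$ on $X$.
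\end{prop}

\begin{proof}
Let $\sE:=\End^0(\sF)$, with character $\chi^2-1$, and let $\kappa$ be the trace of Frobenius on the $G$-invariants of $\sE\otimes\sE$. If $K$ is a maximal compact subgroup of $\Ga$, then $\kappa$ is the average of $(\chi^2-1)^2$ over $X\cap K$. Since $\chi$ is real on $K$ and $X\cap K$ is Zariski dense in $X$, we get $\kappa\ge0$ and the last assertion.

As $\Ga/G$ is finite, $\kappa$ is an algebraic integer. The $L$-function of $\sE\otimes\sE$ has rational coefficients. Its $H^2_c$ has weight $2$, while its $H^1_c$ has weights $\le1$ \cite{De1}. Hence the trace $N\kappa$ of Frobenius on $H^2_c$ is rational, and $\kappa\in\Z$.

An irreducible representation $W$ of $G$ occurs in $\End V$ with multiplicity $\dim\Hom_G(V\otimes W,V)\le\dim W$. Therefore $h^2_c(\sE\otimes\sE)=\dim\End_G(\sE)\le D^2$. The slopes of $\sE\otimes\sE$ are at most $1+1/D$, so $h^1_c\le D^2+D^3<d^3$. The estimate now follows from the trace formula.
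\end{proof}

\emph{From here to the end of \S\ref{local} we assume that}
\begin{equation}\label{hyp}
f\in k[x]\text{ is reduced of degree }d\ge3,\qquad d^6\le N,\qquad \Tr f\text{ is bent}.
\end{equation}

\begin{cor}\label{flat}
We have $\chi(x)=\pm1$ for all $x\in X$. The group $\Ga$ is finite, $\chi$ is integer valued, and the odd part $m$ of $D$ is coprime to $N-1$.
\end{cor}

\begin{proof}
Proposition \ref{moment} gives $\kappa<1$, whence the first statement. Thus $\chi$ is a nonzero constant on a component $xG^\circ$ of $X$. Averaging over a maximal compact subgroup of $G^\circ$ shows that $V^{G^\circ}\ne0$. By irreducibility $G^\circ$ acts trivially, so $\Ga$ is finite. By Chebotarev's theorem $\chi$ is rational, hence integer valued.

Choose $x\in X$ in the decomposition group at $\infty$, and let $\gamma$ be the image of an element of $I$ that generates $I/P$. Identify the set of $P$-constituents of $V$ with $\Z/m$, so that $\gamma$ acts by adding $1$. Then $x$ acts by an affine map with linear part $N^{\pm1}$. If $\gcd(N-1,m)>1$, some $\gamma^ix\in X$ fixes no constituent and has trace $0$, which is impossible.
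\end{proof}

\section{Translations and tensor decompositions}
Consider the group
$$W:=\{a\in\kb\mid f(x+a)\equiv f(x)\}=\{a\in\kb\mid \sF\otimes\sL_{at}\cong\sF\}.$$
It is finite and Galois stable. Since $\Tr f$ is bent, $W\cap k=0$. The lifts to $\sL_f$ of the translations in $W$ form a central extension of $W$ by the scalars. Let $W_0$ be the radical of its commutator pairing.

\begin{lem}\label{descent}
If $W_0\neq0$, then $f\equiv f_1\circ L$, where $L\in k[x]$ is an additive polynomial permuting $k$, and $f_1$ satisfies \eqref{hyp} and has degree less than $d$.
\end{lem}

\begin{proof}
Put $L(x):=\prod_{a\in W_0}(x+a)$. It permutes $k$ because $W_0\cap k=0$. Over $W_0$ the central extension is abelian, so it splits, and geometrically $\sL_f\cong L^*\sM$ for some $\sM$ of rank one. The possible $\sM$ form a torsor under the character group of $W_0$. Frobenius acts on this torsor by an affine map whose linear part has no nonzero fixed vector. Hence exactly one $\sM$ is Frobenius invariant. Its inverse has the same properties, so $\sM$ has order $2$. Thus $\sM=\sL_{f_1}$ with $f_1\in k[x]$ reduced.

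The function $\Tr f_1$ is bent, so $\deg f_1\ge3$. As $L_*\sL_f$ is a sum of $|W_0|$ twists of $\sM$ by additive characters, Euler characteristics give $d-1=|W_0|(\deg f_1-1)$.
\end{proof}

Suppose now that $W_0=0$. By Lemma \ref{small}, the sum of the rank one subsheaves of $\End(\sF)$ is $\bigoplus_{a\in W}\sL_{at}$. It is a subalgebra of $\End V$, normalized by $\Ga$. It is spanned by the Fourier transforms of the lifted translations, so it is a twisted group algebra of $W$ with nondegenerate commutator pairing. Hence it is a full matrix algebra $\End H$, and
$$V=H\otimes U$$
with $\Ga$ acting projectively on both factors. Let $\Gb\lhd\Gab\le\PGL(U)$ be the images of $G$ and $\Ga$. The summand $\End^0U$ of $\End^0V$ has no constituent of rank one. So Lemma \ref{small} gives
\begin{equation}\label{big}
\text{every nonzero $G$-submodule of $\End^0U$ has dimension at least $D$.}
\end{equation}

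\begin{lem}\label{even}
Suppose that $W_0=0$ and that $\Tr f$ is not quadratic. Then $\dim U$ is even, and $\Gab/\Gb$ is not a $2$-group.
\end{lem}

\begin{proof}
(a) If $\dim U=1$, then $\End(\sF)$ is a sum of distinct additive characters. By Lemma \ref{euler}(i), each $f(x+a)-f(x)$ is then equivalent to a polynomial of degree $\le1$. So all derivatives of $\Tr f$ are affine and $\Tr f$ is quadratic, contrary to assumption.

(b) Suppose that $\dim U>1$ is odd, so that $\dim U<D$. The group $\pi_1(\A^1/\kb)$ has cohomological dimension $\le1$, so its map to $\Gb$ lifts to the preimage of $\Gb$ in $\SL(U)$. This preimage is an extension of $\Gb$ by a group of odd order. Hence the pro-$2$ groups $I^u$ with $u>1+1/D$ still act trivially. As $U$ is irreducible, this contradicts Lemma \ref{small}.

(c) If $\Gab/\Gb$ were a $2$-group, the image of $X$ in $\Gab$ would contain the $2$-part of each of its elements. Then some $x\in X$ would be of the form $x_H\otimes x_U$, with $x_H$ of finite order and $x_U$ of $2$-power order. Modulo a prime above $2$, the trace of $x_U$ is congruent to $\dim U$, hence to $0$. This contradicts $\chi(x)=\pm1$.
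\end{proof}

\begin{prop}\label{socle}
Under the hypotheses of Lemma \ref{even}, $\Gb$ has a unique minimal normal subgroup $M$. We have $M\cong S^r$ with $S$ non-abelian simple and $r\le2$. Moreover $U$ is the tensor product of irreducible projective representations of the $r$ factors, all of the same even dimension $\delta$. One of these representations is invariant under a non-inner automorphism of $S$ of odd order.
\end{prop}

\begin{proof}
(a) Let $M$ be a minimal normal subgroup of $\Gb$. The algebra $\mathcal C:=(\End U)^M$ is semisimple and $G$-stable. By \eqref{big}, a $G$-stable unital subalgebra of $\End U$ of dimension at most $D$ consists of scalars. This applies to the centre of $\mathcal C$, so $\mathcal C$ is a matrix algebra. It then applies either to $\mathcal C$ or to its commutant, since the product of their dimensions is $(\dim U)^2$. The commutant contains the preimage of $M$. Hence $\mathcal C$ consists of scalars, and $M$ is irreducible.

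(b) Suppose that $M$ is abelian. Then $\End U$ is the direct sum of the lines spanned by the lifts of the elements of $M$. Thus $|M|=(\dim U)^2$, and $M$ is an elementary abelian $2$-group. Choose a $G$-orbit of odd length in $M\setminus\{1\}$. It gives a summand $\pi_*\sM$ of $\End^0(\sF)$, where $\pi:Y\to\A^1$ is connected and finite \'etale of odd degree, and $\sM$ has rank one and order at most $2$.

Let $Y$ have genus $g$ and $c$ points at infinity. Lemma \ref{euler}(ii) says that $\sM$ is nontrivial and that
$$2-2g-c-\Swan(\sM)=0,$$
where $\Swan(\sM)$ is the total Swan conductor. So $g=0$ and $c\le2$. If $c=2$, then $\sM$ is a tame character of $\mathbb G_m$ of order $2$, which does not exist. So $c=1$. Then $\pi$ is tame at $\infty$, hence trivial, and $\pi_*\sM$ has rank one. This contradicts \eqref{big}.

(c) Thus $M=S^r$, and $U=U_1\otimes\dots\otimes U_r$ with all $U_i$ of the same dimension $\delta$. By Lemma \ref{even}, $\delta$ is even. Being perfect and irreducible, $M$ has trivial centralizer in $\PGL(U)$. So $M$ is the only minimal normal subgroup of $\Gb$, and $\Gab\le\Aut(M)$. The permutation representation of $G$ on the $r$ factors has dimension $r<\delta^r\le D$. By Lemma \ref{small} its image is a $2$-group, so $r$ is a power of $2$. Applying \eqref{big} to $\bigoplus_i\End^0U_i$ gives $r(\delta^2-1)\ge\delta^r$, which rules out $r\ge4$.

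Finally, by Lemma \ref{even} there is an element of odd order in $\Gab\setminus M$. It normalizes each factor of $M$, preserves each $U_i$ up to equivalence, and induces a non-inner automorphism on at least one factor.
\end{proof}

\section{The monodromy group}\label{group}
We need the following known facts about a finite simple group $S$ for which $\Out(S)$ is not a $2$-group. Such a group is of Lie type. Let $\mathbf G$ be the corresponding adjoint algebraic group.

\begin{enumerate}[(F1)]
\item The automorphisms of $S$ induced by algebraic automorphisms of $\mathbf G$ form a normal subgroup of $\Aut(S)$ with cyclic quotient \cite[\S2.5]{GLS}.

\item In odd characteristic, every nontrivial complex projective representation of $S$ has dimension greater than $2\dim\mathbf G$. Indeed, either the field of definition has at least $27$ elements, or $S$ is one of $\PSL_\nu(q)$ with $\nu\ge3$, $q\ge7$; $\PSU_\nu(q)$ with $\nu\ge3$, $q\ge5$; $D_4(q)$, ${}^3D_4(q)$, $E_6(q)$, ${}^2E_6(q)$. The claim then follows from the bounds of \cite{LS}. The closest cases are $\PSL_2(27)$ and $\PSU_3(5)$, where it reads $13>6$ and $20>16$.

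\item In characteristic $2$, the Schur multiplier of $S$ has odd order unless $S$ is $\PSL_3(4)$, $\PSU_6(2)$, $\Omega_8^+(2)$, ${}^2B_2(8)$ or ${}^2E_6(2)$. In these five cases, every non-inner automorphism of odd order acts without nontrivial fixed points on the $2$-part of the multiplier \cite[\S\S6.1, 6.3]{GLS}.

\item In characteristic $2$, let $w$ be the least degree of a nontrivial unipotent character of $S$. Every irreducible character of the simply connected group whose degree is even and at most $w$ is unipotent of degree $w$. The unipotent character of degree $w$ is unique, except for ${}^2B_2$ and ${}^2F_4$, where there is a pair of non-real ones. For $\PSU_\nu(q)$ with $\nu$ even, and for ${}^2D_\nu$, ${}^3D_4$ and ${}^2E_6$, it lies in the principal series. All this is read off from the tables of smallest degrees in \cite{TZ} and \cite{Lu}.

\item The unipotent characters of degree $w$ in (F4) extend to $\Aut(S)$ \cite[Theorems 2.4 and 2.5]{Ma}.

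\item Unipotent characters in the principal series are afforded by real representations \cite{BC}. Rational valued unipotent characters of untwisted groups are afforded by rational representations \cite[Theorem 0.2]{Lus}.
\end{enumerate}

\begin{thm}\label{unitary}
Suppose that $W_0=0$ and that $\Tr f$ is not quadratic. Then $W=0$, and $G$ has a normal subgroup $S\cong\PSU_\nu(q)$, with $q$ even and $\nu\ge3$ odd. This subgroup is normal in $\Ga$, and $\chi|_S$ is the Weil character of degree
$$D=\frac{q^\nu-q}{q+1}.$$
\end{thm}

\begin{proof}
(a) Use the notation of Proposition \ref{socle}, which shows that $\Out(S)$ is not a $2$-group. Let $\widetilde S\le\Aut(S)$ be the image of the normalizer in $G$ of one factor of $M$. We claim that
\begin{equation}\label{dimbound}
r\dim\Phi\ge D\ge\delta^r
\end{equation}
for every representation $\Phi$ of $\widetilde S$, in characteristic $\ne2$, that is nontrivial on $S$. Otherwise we induce $\Phi$ to $G$. By Lemma \ref{small}, the result has only one-dimensional composition factors. So the perfect group $M$ acts trivially on it, which is absurd.

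(b) Suppose that $S$ has odd characteristic. A character of the cyclic quotient in (F1), restricted to $\widetilde S$, induces to a representation of $G$ of dimension $r<D$. By Lemma \ref{small} this character has order at most $2$. Hence a subgroup of index at most $2$ in $\widetilde S$ acts on the Lie algebra of $\mathbf G$. Inducing to $\widetilde S$ and using \eqref{dimbound}, we get $\delta^r\le2r\dim\mathbf G$. As $r\le2$, this gives $\delta\le2\dim\mathbf G$, contrary to (F2).

(c) So $S$ has characteristic $2$. By (F3) and the last assertion of Proposition \ref{socle}, $\delta$ is the degree of an irreducible character of the simply connected group. As $\delta$ is even, (F4) gives $\delta\ge w$. On the other hand, (F5) and \eqref{dimbound} give $rw\ge D\ge\delta^r$. Since $w>2$, we conclude that $r=1$ and $D=\delta=w$.

In particular $V=U$, so $W=0$. By (F4), the last term of the derived series of $G$ is $S$ itself, acting by a unipotent character of degree $w$. This character is rational valued and symplectic. By (F4) and (F6), the only possibility is $S=\PSU_\nu(q)$ with $\nu$ odd. Its unipotent character of least degree $>1$ is the stated Weil character.
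\end{proof}

\section{Traces on outer cosets of unitary groups}\label{cosets}
Let $q=2^s$, and let $\nu\ge3$ be odd. Give $\F_{q^2}^\nu$ the standard Hermitian form, and let $\varphi$ be the map that squares all coordinates. Every automorphism of $S=\PSU_\nu(q)$ is induced by $\Gamma:=\GU_\nu(q)\rtimes\langle\varphi\rangle$.

The group $\Gamma$ acts on an extraspecial $2$-group with central quotient $\F_{q^2}^\nu$. Hence it acts projectively on the faithful irreducible representation of that group, of dimension $q^\nu$. On a subgroup of odd order this action has a canonical linearization. Its character is
$$y\mapsto\pm|\Fix(y)|^{1/2},$$
where $\Fix(y)$ is the set of vectors of $\F_{q^2}^\nu$ fixed by $y$; see \cite[Theorem 13.6]{Is}. The invariants of the group $\mu_{q+1}$ of scalars afford the Weil character of degree $(q^\nu-q)/(q+1)$, see \cite{Ge}. Therefore, in the situation of Theorem \ref{unitary}, if $x\in\Ga$ acts on $S$ as an element $y\in\Gamma$ of odd order, then Schur's lemma gives
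\begin{equation}\label{weil}
|\chi(x)|=\frac1{q+1}\Bigl|\sum_{z\in\mu_{q+1}}\pm|\Fix(zy)|^{1/2}\Bigr|.
\end{equation}
The summands are constant on conjugacy classes of $\mu_{q+1}\langle y\rangle$.

\begin{thm}\label{three}
In Theorem \ref{unitary} we have $\nu=3$ and $\gcd(s,n)=1$. In particular $d=q^2-q+1$, with $s\ge3$ odd. There is $c\in k$ such that the Airy sheaf of $f(x+c)$ has geometric monodromy group $\PSU_3(q)$.
\end{thm}

\begin{proof}
(a) Let $y=\mathrm{diag}(\epsilon,1,\dots,1)\varphi^j$ with $\epsilon\in\mu_{q+1}$, and suppose first that $\varphi^j$ has odd order. Its fixed field is then $\F_{q_0^2}$, where $q$ is an odd power of $q_0$. The norm $\mathrm{Nm}$ to this field maps $\mu_{q+1}$ onto $\mu_{q_0+1}$. The class of $zy$ depends only on $\mathrm{Nm}(z)$. By Hilbert's Theorem 90, the first coordinate contributes a factor $q_0$ to $|\Fix(zy)|^{1/2}$ when $\mathrm{Nm}(z\epsilon)=1$. Each other coordinate does so when $\mathrm{Nm}(z)=1$. Otherwise the factors are $1$.

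Let $x\in\Ga$ act as $y$. If $\mathrm{Nm}(\epsilon)=1$, then \eqref{weil} expresses $(q_0+1)\chi(x)$ as a sum of $\pm q_0^\nu$ and $q_0$ terms $\pm1$. So $\chi(x)$ is even. If $\mathrm{Nm}(\epsilon)\ne1$, then
$$|\chi(x)|\ge\frac{q_0^{\nu-1}-q_0-(q_0-1)}{q_0+1},$$
which exceeds $1$ unless $(\nu,q_0)=(3,2)$.

(b) Each coset of $S$ in $X$ contains an element $x$ that acts as some $y=\mathrm{diag}(\epsilon,1,\dots,1)\varphi^j$. Suppose that $\varphi^j$ has even order. Then $\gcd(j,2s)$ divides $s$, so $\gcd(2^j-1,q+1)=1$, and $y$ is conjugate in $\Gamma$ to $\varphi^j$. The $2'$-part $x'$ of $x$ therefore acts as a conjugate of a power of $\varphi$ of odd order. By (a), $\chi(x')$ is even. But $\chi(x)\equiv\chi(x')\pmod2$, contrary to Corollary \ref{flat}.

So $\varphi^j$ has odd order for every coset of $S$ in $X$, and (a) gives $\nu=3$. By Corollary \ref{flat}, the odd part $q-1$ of $D=q(q-1)$ is coprime to $N-1$. That is, $\gcd(s,n)=1$. As $n$ is even and $S$ is simple, $s$ is odd and at least $3$.

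(c) Every element of $G$ is a quotient of two elements of $X$. By (b), the image of $G$ in $\Out(S)$ has odd order. It is therefore trivial, because $\A^1/\kb$ has no nontrivial connected Galois covering of odd degree. Thus $G$ is $S$ or $S\times\{\pm1\}$. In the first case take $c=0$. In the second, the quadratic character of $G$ is some $\sL_{ct}$ by Lemma \ref{small}, and $c\in k$ because this character is unique. The Airy sheaf of $f(x+c)$ is $\sF_f\otimes\sL_{ct}$, whose group is $S$.
\end{proof}

\section{Ramification at infinity}\label{local}
The result of this section is purely geometric.

\begin{thm}\label{poly}
Let $q=2^s\ge4$ and $d=q^2-q+1$. Let $f$ be reduced of degree $d$, and suppose that $\sF_f$ has geometric monodromy group $\PSU_3(q)$. Then $f=\alpha x^d+\beta x$.
\end{thm}

\begin{proof}
(i) \emph{The inertia group.} A Sylow $2$-subgroup of $\PSU_3(q)$ is
$$R=\{(a,b)\in\F_{q^2}^2\mid b^q+b=a^{q+1}\},$$
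with centre and Frattini subgroup $Z\cong\F_q$. Distinct Sylow $2$-subgroups meet trivially. The normalizer of $R$ is $R\rtimes T$, where $T$ is a subgroup of $\F_{q^2}^\times$ acting by $(a,b)\mapsto(\lambda a,\lambda^{q+1}b)$. We have $V|_R=\bigoplus_\omega V_\omega$, where $\omega$ runs over the nontrivial characters of $Z$, and $V_\omega$ is the irreducible of dimension $q$ with central character $\omega$.

We may assume that the image of $P$ lies in $R$. Its constituents on $V$ have dimension $q$, so it maps onto $R/Z$ and equals $R$. The image of $I$ is then $R\rtimes C$ with $C\le T$. It permutes the $V_\omega$ transitively, so $C\supseteq\F_q^\times$. The image of $I^{1+1/D}$ is central in $R$ and fixes no nonzero vector, so it is $Z$.

The summands $V_\omega\otimes V_{\omega'}^\vee$ of $\End V$ with $\omega\ne\omega'$ have slope $1+1/D$ and total dimension $D(D-q)$. Each $V_\omega\otimes V_\omega^\vee$ is the regular representation of $R/Z$. By Lemma \ref{euler}(ii), the slopes of the nontrivial characters of $R/Z$ add up to
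$$\frac{D^2-1-(D+1)(D-q)}{q-1}=d.$$

Suppose that $C=\F_q^\times$. Then the ramification groups in $R/Z$ are $\F_q$-subspaces, and the slopes lie in $\frac1{q-1}\Z$. So $q-1$ characters have slope $j_1/(q-1)$ and $q^2-q$ have slope $j_2/(q-1)$, where $0<j_1\le j_2$ and $j_1+qj_2=d$. This forces $j_2=q-1$. Thus $I^1/I^{1+}$ maps onto a nonzero subgroup of $R/Z$. But $I$ centralizes $I^1/I^{1+}$, whereas $C$ fixes no nonzero element of $R/Z$, a contradiction.

Hence $C\ne\F_q^\times$, and $C$ acts irreducibly on $R/Z$. So all nontrivial characters of $R/Z$ have slope $d/(q^2-1)$.

\smallskip
(ii) \emph{Equations.} Let $z^{q^2-1}=t$ and $K:=\kb((1/z))$. Over $K$ the image of inertia is $R$. The break on $R/Z$ is $d$, and the largest break is
$$\rho:=(q^2-1)(1+1/D)=q^2+1/q.$$
We pass freely to perfect closures, which does not change Galois groups, and we write $\wp_q(h):=h^q+h$. For $A,B\in K$ the equations
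$$y^{q^2}+y=A,\qquad u^q+u=y^{q+1}+B$$
define an $R$-torsor $[A,B]$, on which $(a,b)$ acts by $(y,u)\mapsto(y+a,\,u+a^qy+b)$. Every $R$-torsor has this form. Indeed, its quotient by $Z$ is given by some $A$, and two lifts of this quotient differ by a $Z$-torsor. Also $[A,B]\cong[A,B']$ if and only if
\begin{equation}\label{iso}
B-B'\in\wp_q(K)+\F_{q^2}A.
\end{equation}
The second term accounts for the translations of $y$, as $\wp_q(a^qy+ay^q)=a^qA$.

Modulo $\wp_{q^2}$ we may write $A$ uniquely as a linear combination of monomials $z^{m/2^i}$, with $m$ odd and positive and $0\le i<2s$. By (i), the largest $m$ that occurs is $d$. After applying a field automorphism to $R$, we may assume that $z^d$ itself occurs.

For $\xi\in\F_{q^2}^\times$, the substitution $z\mapsto\xi z$ changes our torsor by the action of an element of $C$. So it multiplies $A$ by a scalar, and every monomial of $A$ has $m\equiv2^id\pmod{q^2-1}$. In base $2$, the number $d$ consists of $s$ ones, then $s-1$ zeros, then a one. Multiplication by $2$ modulo $q^2-1$ rotates these digits. The rotated number is odd exactly for $0\le i\le s$. Hence
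$$A=\sum_{i=0}^sc_iz^{m_i/2^i},\qquad m_i:=q^2-1-2^i(q-2),\qquad m_0=d,\quad c_0\ne0.$$

The same substitution multiplies $B$ by $\xi^{d(q+1)}=\xi^{q+1}$, up to \eqref{iso}. Averaging over the odd order group $\F_{q^2}^\times$, we may assume that it does so exactly. Then we may write $B$ as a combination of monomials $z^{m/2^i}$ with
\begin{equation}\label{Bterms}
m>0\text{ odd},\qquad 0\le i<s,\qquad m\equiv2^i(q+1)\pmod{q^2-1}.
\end{equation}
Here $m$ determines $i$.

\smallskip
(iii) \emph{Small changes of variable.} Normalize the valuation $v$ by $v(1/z)=1$. Let $\sigma:z\mapsto z(1+\varepsilon)$ be an automorphism of a tame extension $K'$ of $K$, with $v(\varepsilon)>d$. Then $\sigma A-A$ has positive valuation. So $\eta:=\sum_{l\ge0}(\sigma A-A)^{q^{2l}}$ converges, and $\eta^{q^2}+\eta=\sigma A-A$. The equivariant substitution $(y,u)\mapsto(y+\eta,\,u+y^q\eta)$ shows that
\begin{equation}\label{move}
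\sigma[A,B]\cong[A,\ \sigma B+A\eta^q].
\end{equation}
We have dropped the term $\eta^{q+1}$, which has positive valuation.

Now take $\varepsilon=\theta z^{-\tau}$, with $\theta\in\kb$ and with $\tau>\rho$ a rational number of odd denominator. By a theorem of Deligne \cite{De2}, an automorphism of a local field that fixes the residue field and multiplies a uniformizer by a unit $\equiv1$ modulo the $j$-th power of the maximal ideal preserves every torsor whose breaks are less than $j$. So \eqref{iso} and \eqref{move} give
\begin{equation}\label{theta}
\Theta:=\sigma B-B+A\eta^q\in\wp_2(K')+\F_{q^2}A\qquad\text{for all }\theta.
\end{equation}

Expand $\Theta$ in monomials in $z$ and $\varepsilon$, discarding those of non-negative valuation. Replace each remaining monomial by its $2^j$-th power, for the $j\in\Z$ that gives it the form $\gamma z^\lambda\varepsilon^b$ with $b$ an odd positive integer. This does not change $\Theta$ modulo $\wp_2$. We claim that, after collecting terms, every $\gamma$ is zero.

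Indeed, by \eqref{theta} the class of $\Theta$ modulo $\wp_2$ is the same for infinitely many $\theta$. Each coefficient of its Artin--Schreier normal form is a finite sum of terms $(\gamma\theta^b)^{2^j}$. In a given coefficient, the exponent $2^jb$ of $\theta$ determines $b$, $j$ and hence $\lambda$. So no cancellation is possible, and the claim follows. Taking $b=1$ and letting $\tau$ approach $\rho$, we find:
\begin{equation}\label{vanish}
\text{for every $\lambda>\rho$, the total coefficient of $z^\lambda\varepsilon$ is zero.}
\end{equation}

\smallskip
(iv) \emph{Consequences of \eqref{vanish}.} The monomials $z^\lambda\varepsilon$ come from the terms $\varepsilon^{2^h}$, $h\ge0$, in the binomial expansions. Those from $A\eta^q$ have
$$\lambda=2^{-h}\bigl(m_i+2^{i-j}m_j\,q^{-1-2l}\bigr),\qquad 0\le i,j\le s,\quad l\ge0.$$
If $h\ge1$, then $\lambda\le(q^2+q)/2<\rho$. If $j\ge1$ or $l\ge1$, then
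$$\lambda\le m_i+2^id/(2q)<q^2-1,$$
because $d/(2q)<q/2\le q-2$. If $h=j=l=0$, then
$$\lambda=\lambda_i:=q^2-1+2^i(1+1/q),$$
with coefficient $c_0^{2^i/q}c_i^{2^i}$. We have $\rho=\lambda_0<\lambda_1<\dots<\lambda_s=q^2+q$, and no $\lambda_i$ is an odd integer.

A monomial $z^{m/2^i}$ of $B$ contributes $\lambda=m$ with nonzero coefficient, and otherwise only smaller values of $\lambda$. Applying \eqref{vanish} to the largest $m$ shows that $m\le\rho$. By \eqref{Bterms}, $m/(q+1)$ is then odd, at most $q-1$, and congruent to $2^i$ modulo $q-1$. Hence $m=q+1$ and $i=0$. Now \eqref{vanish} at $\lambda_1,\dots,\lambda_s$ gives $c_1=\dots=c_s=0$. Thus our torsor is
$$[c_0z^d,\ b_0z^{q+1}]\qquad\text{for some }b_0\in\kb.$$

\smallskip
(v) \emph{Conclusion.} The translation $t\mapsto t+\beta$ lifts to $z\mapsto z(1+\varepsilon)$ with $\varepsilon=\beta z^{1-q^2}+\cdots$, of valuation $q^2-1>d$. In \eqref{move}, the only term of $\sigma B-B+A\eta^q$ with a pole is then $c_0^{q+1}\beta^qz^{q+1}$. Translating $t$ amounts to adding $\beta x$ to $f$. So for a suitable $\beta$, the polynomial $g:=f+\beta x$ has torsor $[c_0z^d,0]$.

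Let $\zeta^{d(q+1)}=1$. The substitution $z\mapsto\zeta z$ changes this torsor by the automorphism $(a,b)\mapsto(\zeta^da,b)$ of $R$. This automorphism fixes $Z$ pointwise, so it preserves $V|_R$. The substitution multiplies $t$ by $\zeta^{q^2-1}$. Since $\gcd(d,q-1)=1$, these multipliers run over all $d$-th roots of unity $\xi$. So the Airy sheaves of $g(x)$ and $g(\xi x)$ are isomorphic under $P$. By Lemma \ref{euler}(iii), $g(\xi x)=g(x)$ for all such $\xi$. Hence $g=\alpha x^d$.
\end{proof}

\section{The classification}
We can now prove the main result.

\begin{thm}\label{main}
Let $n$ be even, $k=\F_{2^n}$, and let $f\in k[x]$ have degree at most $2^{n/6}$. Then $\Tr f$ is bent if and only if one of the following holds.
\begin{enumerate}[\rm(i)]
\item $\Tr f$ is a quadratic function whose alternating bilinear form is nondegenerate.
\item $\Tr f$ differs by an affine function from
$$\Tr\bigl(\alpha\,(L(x)+c)^{4^s-2^s+1}\bigr),$$
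where $s\ge3$ is coprime to $n$, $\alpha\in k$ is not a cube, $c\in k$, and $L\in k[x]$ is an additive polynomial permuting $k$.
\end{enumerate}
\end{thm}

\begin{proof}
The functions in (i) are bent, and so are those in (ii), by \cite{DD,LL}. Conversely, let $\Tr f$ be bent and not quadratic. We may assume that $f$ is reduced, so that \eqref{hyp} holds, and we argue by induction on $d$. Both families are stable under additive permutations of $k$. So by Lemma \ref{descent} we may assume that $W_0=0$. Theorems \ref{unitary}, \ref{three} and \ref{poly} then give
$$f(x+c)\equiv\alpha x^{4^s-2^s+1}+\beta x,$$
with $c,\alpha,\beta\in k$, $s\ge3$ and $\gcd(s,n)=1$. By \cite{DD,LL} again, $\alpha$ is not a cube.
\end{proof}

\begin{cor}
A polynomial over a finite field of characteristic $2$ is exceptional bent if and only if it is of type {\rm(i)} or {\rm(ii)} over infinitely many extensions. If its degree is $d$, then it is of one of these types over every extension $\F_{2^n}$ with $n\ge6\log_2d$ over which it is bent.
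\end{cor}

\begin{cor}\label{mono}
Let $d\le2^{n/6}$ be odd, and suppose that $\Tr(\alpha x^d)$ is bent on $\F_{2^n}$. Then $d=2^s+1$, or $d=4^s-2^s+1$ with $\gcd(s,n)=1$.
\end{cor}

\begin{proof}
We may assume that $d$ has at least three nonzero binary digits. As $d<2^{n/2}$, the function is then not quadratic. Let $2^b$ be the second lowest of these digits. The exponent $d-2^b$ is odd and exceeds $d/2$, and it occurs in $(x+a)^d-x^d$ for every $a\ne0$. So it survives reduction, and $W=0$. Now apply Theorem \ref{three}.
\end{proof}

\begin{cor}\label{gap}
Let $n$ be even and let $f\in\F_{2^n}[x]$ have degree at most $d$. If $\Tr f$ is not as in {\rm(i)} or {\rm(ii)} of Theorem \ref{main}, then
$$\max_{t\in\F_{2^n}}\widehat f(t)^2\ \ge\ \bigl(2-d^3\,2^{-n/2}\bigr)\,2^n.$$
\end{cor}

\begin{proof}
By Parseval's identity, $\widehat f^{\,2}/N$ has mean $1$. So we may assume that $d^6\le N$, and also that $\Tr f$ is not affine. Then $\Tr f$ is not bent, so $\kappa\ge1$ in Proposition \ref{moment}. Hence the mean of $\widehat f^{\,4}/N^2$ exceeds $2-d^3/\sqrt N$. This mean is at most the maximum of $\widehat f^{\,2}/N$.
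\end{proof}

\begin{rmk}
The Suzuki groups were excluded in Theorem \ref{unitary} because $V$ is symplectic. For functions with values in $\Z/4$, given by Witt vectors of length two, they do occur. By \cite[Theorem 6.1 and Corollary 9.5]{AKNOT}, the Airy sheaf of $[x^5,x^{15}]$ has geometric monodromy group ${}^2B_2(8)$, and its normalized traces over $\F_{2^n}$ have absolute value $1$ when $3\nmid n$. A quaternary version of Theorem \ref{main} must therefore have a longer list.
\end{rmk}

\end{document}
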